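\documentclass{article}
\usepackage{amsthm,amsmath,amssymb,hyperref}
\usepackage[utf8]{inputenc}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}{Proposition}
\newtheorem*{hyp}{Hypothesis}
\newtheorem{lem}{Lemma}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Powers of positive contractions: the maximal inequality and its endpoint.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the positive contractions $T$ of $L^p$, $1<p<+\infty$, for which $f\mapsto\sup_n|T^nf|$ is bounded on $L^p$. They are exactly those having an analytic power. Sufficiency follows from a theorem of Le Merdy and Xu, and we prove necessity. For a Markov operator, reversible or not, we show that a weak inequality for indicators at a single level already implies Rota's $L\log L$ inequality and an $L^p$ bound of the optimal order $p/(p-1)$. In the case of $k$ conditional expectations applied cyclically, the iterates of any $f\in L\log L$ converge almost surely and have an integrable supremum, as was known for $k=2$. The best constant is linear in $k$ up to a logarithmic factor.
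\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The maximal inequality for powers}

\noindent In ergodic theory, probability and harmonic analysis, the pointwise convergence of an averaging procedure is usually derived from a maximal inequality. The Ces\`aro means of a positive contraction always satisfy one. The iterates themselves may not, and only sufficient conditions are available for general operators. We begin with the inequality and its history.\smallskip

\noindent\textbf{The inequality.} Let $1<p<+\infty$ and let $T$ be a linear contraction of $L^p$ which is positive, meaning that $Tf\geqslant0$ whenever $f\geqslant0$. Akcoglu \cite{Akc} proved that $\sup_n|n^{-1}\sum_{j<n}T^jf|$ has norm at most a constant times $\|f\|_p$. We are concerned with the stronger property
\begin{equation}\label{max}
\Big\|\sup_{n\geqslant0}|T^nf|\Big\|_p\leqslant A\|f\|_p,\quad f\in L^p .
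\end{equation}
It holds for a rational rotation of the circle and fails for an irrational one.\smallskip

\noindent\textbf{Known conditions.} Stein \cite{Stein} obtained (\ref{max}) for self-adjoint Markov operators. Le Merdy and Xu \cite{LMX} replaced self-adjointness by \textit{analyticity}, also called the Ritt property, which is the bound $\|T^n-T^{n+1}\|=O(1/n)$. Palai and Ray \cite{PR} recently extended such maximal theorems to operators with a Ritt type estimate at finitely many points of the unit circle. A converse is known for convolution by a strictly aperiodic probability on $\mathbb{Z}$. There analyticity amounts to the bounded angular ratio condition of Bellow, Jones and Rosenblatt \cite{BJR}, and Losert \cite{Los} showed that the maximal inequality fails without it. That case rests on the Fourier transform.\smallskip

\noindent\textbf{First open question.} Which positive contractions satisfy (\ref{max})? This is presented as a well-known question at the beginning of \cite{LMX}. To our knowledge no necessary and sufficient condition has been given, even for Markov operators.

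\subsection{Probabilistic motivation}

\noindent\textbf{Two conditional expectations.} Let $E_1,\dots,E_k$ be conditional expectations on a probability space and $T=E_k\cdots E_1$. For $k=2$, Burkholder and Chow \cite{BC} proved that $T^nf$ converges almost surely if $f\in L^2$. Rota \cite{Rota62} represented the even powers of a self-adjoint Markov operator by a reversed martingale. Doob's inequalities then give (\ref{max}) with $A$ of order $p/(p-1)$, and both convergence and an integrable supremum for $f\in L\log L$. Ornstein \cite{Orn} showed that convergence may fail in $L^1$.\smallskip

\noindent\textbf{Three or more.} For $k\geqslant3$ the iteration is not reversible and Rota's representation is not available. Almost sure convergence was conjectured by Burkholder. It was proved by Delyon and Delyon \cite{DD} in $L^2$, by Cohen \cite{Coh} in $L^p$ for $p>1$, and by Cohen, Cuny and Lin \cite{CCL} for convex combinations of products, again for $p>1$.\smallskip

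\noindent\textbf{Second open question.} Does Rota's theorem remain true for $k\geqslant3$? The $L^p$ results just quoted go through complex interpolation or functional calculus. As far as we know, neither the class $L\log L$ nor the order $1/(p-1)$ has been reached.\smallskip

\noindent\textit{Remark A.} The class $L\log L$ is a natural one for the Gibbs sampler, where it consists of the initial laws with finite relative entropy. See Appendix~\ref{appl}.\smallskip

\noindent\textbf{Contributions.} We answer both questions. Inequality (\ref{max}) holds if and only if some power $T^d$ is analytic, and we give the best possible $d$ in terms of $A$. For Markov operators we obtain a dichotomy. Either the weak maximal inequality for indicators fails at every level, or Rota's inequality holds. Products of $k$ conditional expectations fall in the second case, with a constant between $k/\log k$ and $k\log k$ up to universal factors.\smallskip

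\noindent\textbf{Organization of the paper.} Section~\ref{view} describes the method and its sources. Notation and the quoted results are collected in Section~\ref{nota}. The characterization is stated in Section~\ref{gen}, the dichotomy in Section~\ref{mark} and the case of conditional expectations in Section~\ref{cond}. Sections~\ref{pf1} and~\ref{pf2} contain the proofs. Examples and counterexamples are left to the Appendix.

\subsection{A raking-ratio viewpoint}\label{view}

\noindent\textbf{Defects and variance losses.} Products of conditional expectations arise in the analysis by Albertus and Berthet \cite{AB} of the raking-ratio method, which fits a measure to several margins in turn. To prove their Theorem 2.1 they unroll this nonlinear recursion into a linear one, built from conditional expectations, plus a sum of one-step defects. Their Proposition 7 writes the variance removed by the linear recursion as a sum of nonnegative terms, one for each step. With two finite partitions the limit is governed by the powers of a product of two conditional expectations, which they control by a spectral gap.\smallskip

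\noindent\textbf{An analogue without a spectral gap.} Our argument resembles this scheme. Our nonlinear sequence is the truncated orbit $v_n=\min(T^nf,\lambda)$ of a function $f\geqslant0$. Its defects $v_{n+1}-Tv_n$ are nonnegative with total mass at most $\|f\|_1$, and its variance losses add up to at most $2\lambda\|f\|_1$. We bound $\sup_nT^nf$ pointwise in terms of the ergodic maximal function and of these two quantities, summed over the levels $\lambda=4^{-l}$. Each level costs a multiple of $\|f\|_1$, which produces exactly one logarithm.

The converse uses the opposite situation. When an approximate eigenfunction loses almost no variance, its values are transported almost deterministically. The operator then imitates a rotation for a long time, and this contradicts the maximal inequality.\smallskip

\noindent\textit{Remark B.} Several ingredients come from elsewhere. Comparing powers with ergodic means through a square function is Stein's idea \cite{Stein}. Energy bounds for truncations are familiar from equations with $L^1$ data \cite{BG}. Lemma~\ref{nik} is a discrete inequality of Nikolskii type. The rigidity of unimodular eigenvalues belongs to Perron-Frobenius theory, see Rota \cite{Rota61}. Gl\"uck \cite{Glu} used that theory to show that analyticity passes to dominated positive semigroups.

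\section{Main results}

\subsection{The maximal operator and analyticity}\label{nota}

Let $(\mathcal{X},\mathcal{A},\mu)$ be a nontrivial $\sigma$-finite measure space and $T$ a positive contraction of the complex space $L^p(\mu)$. Recall that $|Tf|\leqslant T|f|$. Write
\[
Mf=\sup_{n\geqslant0}|T^nf|,\qquad L(x)=\log(\max(e,x)).
\]
We say that $T$ is \textit{analytic} on $L^p$ with constant $K\geqslant1$ if
\begin{equation}\label{an}
\|(I-T)T^n\|_{L^p\rightarrow L^p}\leqslant\frac{K}{n+1},\quad n\geqslant0 .
\end{equation}
A strongly continuous contraction semigroup $(T_t)$ with generator $\Lambda$ is \textit{bounded analytic} if $\sup_{t>0}t\|\Lambda T_t\|<+\infty$.

\begin{hyp}[MI] For some $A\geqslant1$ and all $f\in L^p$ it holds $\|Mf\|_p\leqslant A\|f\|_p$.
\end{hyp}

\noindent When $\mu$ is a probability we call it $P$ and write $P(f)=\int fdP$. A \textit{Markov operator} is a positive linear operator on $L^1(P)$ with $T1=1$ and $P(Tf)=P(f)$. It contracts every $L^p(P)$. For these operators we also consider a much weaker requirement, known in differentiation theory as a Tauberian condition \cite{HS}.

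\begin{hyp}[TB] For some $\beta\in(0,1)$, some $A\geqslant1$ and all $B\in\mathcal{A}$ it holds $P(M1_B>\beta)\leqslant AP(B)$.
\end{hyp}

\noindent Apart from textbook facts, the proofs use three published results.\smallskip

\noindent\textbf{(R1)} (Le Merdy and Xu \cite{LMX}.) Let $1<p<+\infty$. An analytic positive contraction of $L^p$ satisfies (MI). A bounded analytic semigroup of positive contractions of $L^p$ satisfies $\|\sup_t|T_tf|\|_p\leqslant A\|f\|_p$ for some $A$.\smallskip

\noindent\textbf{(R2)} (See \cite{Lyu,NZ} and Section 2 of \cite{LMX}.) A contraction $T$ of a complex Banach space is analytic if and only if $(z-1)(z-T)^{-1}$ is bounded on $|z|>1$. A strongly continuous contraction semigroup is bounded analytic if and only if $z(z-\Lambda)^{-1}$ is bounded on $\operatorname{Re}z>0$.\smallskip

\noindent\textbf{(R3)} (Hopf \cite{Hopf}.) If $T$ is Markov and $f\geqslant0$ then $Hf=\sup_{n\geqslant1}n^{-1}\sum_{j<n}T^jf$ satisfies $P(Hf>s)\leqslant P(f)/s$ for all $s>0$.

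\subsection{General positive contractions}\label{gen}

Our first result answers the first question.

\begin{thm}\label{char}
Let $1<p<+\infty$. A positive contraction $T$ of $L^p(\mu)$ satisfies (MI) if and only if $T^d$ is analytic on $L^p$ for some integer $d\geqslant1$. If (MI) holds with constant $A$ then one can take
\[
d=\operatorname{lcm}(1,2,\dots,\lfloor A^p\rfloor).
\]
\end{thm}

\noindent\textit{Remark C.} The new part is necessity. The value of $d$ cannot be lowered, as shown in Appendix~\ref{elem}. In particular $T$ itself is analytic if $A<2^{1/p}$. The proof gives the same conclusion for any $A$ if $T$ has no spectral value of modulus one other than $1$, for instance if $T=(I+S)/2$ with $S$ a positive contraction.\smallskip

\noindent In continuous time there is no period, and (R1) has an exact converse.

\begin{pro}\label{semi}
Let $1<p<+\infty$. A strongly continuous semigroup $(T_t)$ of positive contractions of $L^p(\mu)$ is bounded analytic if and only if there exists $A\geqslant1$ such that $\|\max_{t\in F}|T_tf|\|_p\leqslant A\|f\|_p$ for all $f\in L^p$ and all finite $F\subset[0,+\infty)$.
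\end{pro}

\subsection{Markov operators and the endpoint}\label{mark}

For Markov operators the weakest of the usual maximal inequalities implies Rota's.

\begin{thm}\label{dicho}
For a Markov operator $T$ the following are equivalent.
\begin{itemize}
\item[(i)] $T$ satisfies (TB).
\item[(ii)] $T^d$ is analytic on $L^2$ for some integer $d\geqslant1$.
\item[(iii)] There exists $C\geqslant1$ such that, for all $f\in L^1$ and $\lambda>0$,
\[
P\big((Mf-\lambda)^+\big)\leqslant C\,P\Big(|f|\log\Big(\frac{4|f|}{\lambda}\Big)1_{\{|f|>\lambda/2\}}\Big).
\]
\item[(iv)] There exists $C\geqslant1$ such that, for all $1<p<+\infty$ and $f\in L^p$,
\[
\|Mf\|_p\leqslant C\,\frac{p}{p-1}\,\|f\|_p .
\]
\end{itemize}
If (ii) holds with constant $K$ then (iii) and (iv) hold with $C=c_0\,dKL(K)$, where $c_0$ is universal.
\end{thm}

\noindent\textit{Remark D.} Taking $\lambda=2$ in (iii) gives Rota's inequality,
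\begin{equation}\label{rota}
P(Mf)\leqslant2C\big(1+P(|f|L(|f|))\big).
\end{equation}
Thus a weak type $(p,p)$ inequality for one finite $p$, however large, implies (\ref{rota}). The proof of Theorem~\ref{dicho} uses neither (R1) nor any dilation.

\begin{pro}\label{conv}
Let $T$ be a Markov operator analytic on $L^2$. If $P(|f|L(|f|))<+\infty$ then $T^nf\rightarrow\Pi f$ almost surely and in $L^1$, where $\Pi$ is the extension to $L^1$ of the orthogonal projection onto the fixed functions of $T$.
\end{pro}

\noindent\textit{Remark E.} Positivity cannot be dropped from Theorem~\ref{char}, and a weak type inequality is not enough there. Almost sure convergence alone does not imply the conditions of Theorem~\ref{dicho}. Counterexamples are given in Appendix~\ref{counter}.

\subsection{The case of $k$ conditional expectations}\label{cond}

We now answer the second question. No assumption is made on the $\sigma$-fields.

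\begin{thm}\label{prod}
Let $T$ be a convex combination of products of at most $k$ conditional expectations. Then (iii) and (iv) hold with $C=c_1kL(k)$, where $c_1$ is universal. If $P(|f|L(|f|))<+\infty$ then $Mf$ is integrable and $T^nf$ converges almost surely. If $T=E_k\cdots E_1$ with $E_i=\mathbb{E}(\,\cdot\,|\mathcal{A}_i)$, where each $\mathcal{A}_i$ contains the null sets of $\mathcal{A}$, the limit is $\mathbb{E}(f|\mathcal{A}_1\cap\dots\cap\mathcal{A}_k)$.
\end{thm}

\noindent The power of $k$ is the right one.

\begin{pro}\label{lower}
Let $C_k$ be the least constant such that $P(Mf)\leqslant C_k(1+P(|f|L(|f|)))$ for every probability space, every product of at most $k$ conditional expectations and every $f$. There are universal $c_2,c_3>0$ such that
\[
c_2\,\frac{k}{L(k)}\leqslant C_k\leqslant c_3\,kL(k).
\]
\end{pro}

\noindent\textit{Remark F.} The order $p/(p-1)$ is optimal already for $k=2$. Indeed the heat maximal operator of the circle has norm $p/(p-1)$ by \cite{CHMNW}. The heat operator at time $\delta$ is realized by conditioning a stationary Brownian motion on its position at time $\delta/2$, then at time $0$, and $\delta$ is arbitrarily small. We do not claim that $L\log L$ is the largest class for almost sure convergence alone.

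\section{Proofs of general results}\label{pf1}

\subsection{Two facts about the circle}

Let $\mathbb{T}$ be the unit circle and $\dist$ its arc distance. For $m\geqslant2$ let $\mathcal{E}_m$ be the set of roots of unity of order less than $m$. We say that $m$ points of $\mathbb{T}$ are \textit{spread} if their mutual distances are at least $\pi/m$.

\begin{lem}\label{times}
If $\omega\in\mathbb{T}\setminus\mathcal{E}_m$ then there are integers $0\leqslant n_1,\dots,n_m\leqslant2\pi/\dist(\omega,\mathcal{E}_m)$ such that $\omega^{n_1},\dots,\omega^{n_m}$ are spread.
\end{lem}

\noindent\textit{Proof.} If $\dist(\omega^q,1)\geqslant\pi/m$ for all $1\leqslant q<m$, take $n_j=j-1$. The bound holds since $\dist(\omega,\mathcal{E}_m)\leqslant\pi/(m-1)$.

Otherwise $\omega^q=e^{i\theta}$ with $1\leqslant q<m$ and $0<|\theta|<\pi/m$. Let $s=\lceil\pi/(m|\theta|)\rceil$, so that $\pi/m\leqslant s|\theta|<2\pi/m$, and take $n_j=(j-1)qs$. The points are spread and $n_j\leqslant2\pi q/|\theta|$. Finally $\dist(\omega,\mathcal{E}_m)\leqslant|\theta|/q$ because $\omega e^{-i\theta/q}\in\mathcal{E}_m$.$\quad\square$\medskip

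\noindent A contraction $T$ satisfies $\|T^nf-\omega^nf\|\leqslant n\|Tf-\omega f\|$. Hence, for the integers of Lemma~\ref{times},
\begin{equation}\label{eta}
\max_{j\leqslant m}\|T^{n_j}f-\omega^{n_j}f\|\leqslant\frac{2\pi\|Tf-\omega f\|}{\dist(\omega,\mathcal{E}_m)} .
\end{equation}

\begin{lem}\label{resol}
Let $T$ be a contraction of a complex Banach space. Assume that, for some $c>0$ and all $f$,
\begin{equation}\label{below}
\|Tf-\omega f\|\geqslant c\dist(\omega,\mathcal{E}_m)\|f\|,\quad\omega\in\mathbb{T}.
\end{equation}
Then $T^d$ is analytic for $d=\operatorname{lcm}(1,\dots,m-1)$.
\end{lem}

\noindent\textit{Proof.} A spectral value of modulus one lies on the boundary of the spectrum, hence is an approximate eigenvalue. Thus $\omega-T$ is invertible for $\omega\in\mathbb{T}\setminus\mathcal{E}_m$. Let $\zeta\in\mathbb{T}\setminus\{1\}$. All elements of $\mathcal{E}_m$ are $d$-th roots of unity, so $\omega^d=\zeta$ implies $\dist(\omega,\mathcal{E}_m)\geqslant|\zeta-1|/d$. By partial fractions,
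\[
(\zeta-T^d)^{-1}=\frac1d\sum_{\omega^d=\zeta}\omega^{1-d}(\omega-T)^{-1},\qquad\|(\zeta-T^d)^{-1}\|\leqslant\frac{d}{c|\zeta-1|}.
\]
Now let $\zeta\in\mathbb{T}$, $\rho>1$, $\|f\|=1$ and $\delta=\|(\rho\zeta-T^d)f\|$. We have $\delta\geqslant\rho-1$ and $\delta+\rho-1\geqslant c|\zeta-1|/d$. Therefore $|\rho\zeta-1|\leqslant(1+2d/c)\delta$ and (R2) applies.$\quad\square$

\subsection{Proof of Theorem~\ref{char}}

\noindent\textbf{Step 1.} We have
\begin{equation}\label{period}
Mf=\max_{0\leqslant j<d}\ \sup_{n\geqslant0}|(T^d)^nT^jf| .
\end{equation}
If $T^d$ is analytic then (MI) follows from (R1).\medskip

\noindent\textbf{Step 2.} The next lemma says that a maximal inequality prevents a function from being rotated into too many positions.

\begin{lem}\label{rot}
Let $A\geqslant1$ and $m>A^p$. Let $T_1,\dots,T_m$ be positive contractions of $L^p$ such that $\|\max_jT_jg\|_p\leqslant A\|g\|_p$ for all $g\geqslant0$. There is $\eta_0>0$, depending only on $p,A,m$, such that for all spread $\omega_1,\dots,\omega_m$ and all $f\in L^p$,
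\[
\max_{j\leqslant m}\|T_jf-\omega_jf\|_p\geqslant\eta_0\|f\|_p .
\]
\end{lem}

\noindent\textit{Proof.} Let $\|f\|_p=1$ and call $\eta$ the left-hand side. We may assume $\eta\leqslant1$. Since $|T_jf|\leqslant T_j|f|$ and $(a-b)^p\leqslant a^p-b^p$ for $a\geqslant b\geqslant0$,
\[
\big\|T_j|f|-|T_jf|\big\|_p^p\leqslant1-(1-\eta)^p\leqslant p\eta .
\]
The defect $e_j=|T_jf-\omega_jf|+\big|T_j|f|-|f|\big|$ thus satisfies
\[
\|e_j\|_p\leqslant2\eta+(p\eta)^{1/p}\leqslant4\eta^{1/p}.
\]
Put $\alpha=\pi/(2m)$ and $\chi(z)=(\operatorname{Re}z-|z|\cos\alpha)^+$. This function vanishes unless $z\neq0$ and $|\arg z|<\alpha$. For $\zeta\in\mathbb{T}$, positivity gives
\[
T_j\big(\chi(\zeta f)\big)\geqslant\big(\operatorname{Re}(\zeta T_jf)-\cos\alpha\;T_j|f|\big)^+\geqslant\chi(\zeta\omega_jf)-e_j .
\]
The functions $\chi(\zeta\omega_jf)$, $j\leqslant m$, have disjoint supports because the $\omega_j$ are spread. Taking the maximum over $j$ and then the norm, we get
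\[
\Big(\sum_{j=1}^m\|\chi(\zeta\omega_jf)\|_p^p\Big)^{1/p}\leqslant A\|\chi(\zeta f)\|_p+4(m\eta)^{1/p}.
\]
Let $d\zeta$ be the uniform law on $\mathbb{T}$ and $\gamma=(\int\chi(\zeta)^pd\zeta)^{1/p}\in(0,1)$. By homogeneity and rotation invariance, $\int\|\chi(\zeta\omega f)\|_p^pd\zeta=\gamma^p$ for every $\omega\in\mathbb{T}$. Minkowski's inequality in $L^p(d\zeta)$ then yields $m^{1/p}\gamma\leqslant A\gamma+4(m\eta)^{1/p}$. The lemma holds with $\eta_0=(\gamma(1-Am^{-1/p})/4)^p$.$\quad\square$\medskip

\noindent\textbf{Step 3.} Assume (MI) and let $m=\lfloor A^p\rfloor+1$. Given $\omega\in\mathbb{T}\setminus\mathcal{E}_m$, apply Lemma~\ref{rot} to $T_j=T^{n_j}$ and $\omega_j=\omega^{n_j}$, with $n_j$ from Lemma~\ref{times}. By (\ref{eta}) we obtain (\ref{below}) with $c=\eta_0/(2\pi)$. Lemma~\ref{resol} completes the proof.

If moreover $T$ has no spectral value in $\mathbb{T}\setminus\{1\}$ then its resolvent is bounded on $\mathbb{T}$ outside any neighborhood of $1$. Hence (\ref{below}) holds with $m=2$ and a smaller $c$, which justifies Remark C.

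\subsection{Proof of Proposition~\ref{semi}}

One implication is (R1). Conversely, assume the maximal inequality and let $m=\lfloor A^p\rfloor+1$. For real $\tau\neq0$ and a unit vector $f$ in the domain of $\Lambda$,
\[
T_tf-e^{i\tau t}f=\int_0^te^{i\tau(t-s)}T_s(\Lambda f-i\tau f)\,ds .
\]
Apply Lemma~\ref{rot} at the times $t_j=2\pi(j-1)/(m|\tau|)$ with $\omega_j=e^{i\tau t_j}$. It gives $\|\Lambda f-i\tau f\|_p\geqslant c|\tau|$ with $c=\eta_0/(2\pi)$, which is also true for $\tau=0$. For $z=\sigma+i\tau$ with $\sigma>0$, the number $\delta=\|zf-\Lambda f\|_p$ then satisfies $\delta+\sigma\geqslant c|\tau|$. Also $\delta\geqslant\sigma$ by contractivity. Thus $|z|\leqslant(1+2/c)\delta$ and (R2) applies.

\section{Proofs concerning Markov operators}\label{pf2}

In this section $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(P)$. From Section~\ref{reg} on, functions are real and $c$ denotes a universal constant that may change from line to line.

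\subsection{Proof that (i) implies (ii) in Theorem~\ref{dicho}}

Let $m=\lfloor A\rfloor+1$, $\alpha=\pi/(2m)\leqslant\pi/4$ and $\omega\in\mathbb{T}\setminus\mathcal{E}_m$. Take $n_j$ from Lemma~\ref{times} and write $\omega_j=\omega^{n_j}$. Let $f$ take finitely many complex values, with $\|f\|=1$, and put $\eta=\max_j\|T^{n_j}f-\omega_jf\|$. We bound $\eta$ from below.\medskip

\noindent\textbf{Step 1.} The numbers $q_j(z,w)=P(1_{\{f=z\}}T^{n_j}1_{\{f=w\}})$ form a finite two-way table of probabilities. Both of its margins are the law of $f$. Therefore
\begin{equation}\label{table}
\sum_{z,w}q_j(z,w)|w-\omega_jz|^2=2-2\operatorname{Re}P\big(\overline{\omega_jf}\;T^{n_j}f\big)\leqslant2\eta .
\end{equation}

\noindent\textbf{Step 2.} Consider the sectors $\Sigma(z)=\{y\in\mathbb{C}:0<|y|<|z|,\ |\arg(y/z)|<\alpha\}$, with $\Sigma(0)=\emptyset$. The area of $\Sigma(z)$ is $\alpha|z|^2$. If $\varphi\in[0,\pi]$ is the angle between $z$ and $w$ then $|z-w|\geqslant|z|\varphi/\pi$, hence
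\begin{equation}\label{area}
\operatorname{area}(\Sigma(z)\setminus\Sigma(w))\leqslant\alpha(|z|^2-|w|^2)^++\frac{\varphi}{2}|z|^2\leqslant\pi|z||z-w| .
\end{equation}
The final bound is also true if $z$ or $w$ vanishes. For $y\in\mathbb{C}$ let
\[
B_y=\{x:y\in\Sigma(f(x))\},\qquad B_y^j=\{x:y\in\Sigma(\omega_jf(x))\}.
\]
The sets $B_y^1,\dots,B_y^m$ are disjoint, and $\int P(B_y)dy=\int P(B_y^j)dy=\alpha$ for the area measure $dy$.\medskip

\noindent\textbf{Step 3.} On $\{M1_{B_y}\leqslant\beta\}$ we have $T^{n_j}1_{B_y^c}\geqslant1-\beta$. By (TB),
\[
\sum_{j=1}^mP(B_y^j)\leqslant AP(B_y)+\frac1{1-\beta}\sum_{j=1}^mP\big(1_{B_y^j}T^{n_j}1_{B_y^c}\big).
\]
By (\ref{table}), (\ref{area}) and the Cauchy-Schwarz inequality,
\[
\int P\big(1_{B_y^j}T^{n_j}1_{B_y^c}\big)dy=\sum_{z,w}q_j(z,w)\operatorname{area}(\Sigma(\omega_jz)\setminus\Sigma(w))\leqslant\pi\sqrt{2\eta}.
\]
Integrating in $y$ gives $(m-A)\alpha\leqslant m\pi\sqrt{2\eta}/(1-\beta)$. So $\eta$ is at least a positive constant depending only on $A$ and $\beta$. By (\ref{eta}) and the density of simple functions, (\ref{below}) holds on $L^2$. Lemma~\ref{resol} yields (ii).

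\subsection{Regularity in time of the iterates}\label{reg}

Introduce the nonnegative symmetric bilinear form
\[
\mathcal{D}(g,g')=\langle g,g'\rangle-\langle Tg,Tg'\rangle,\qquad\mathcal{D}(g)=\mathcal{D}(g,g).
\]
Since $T$ preserves the mean, $\mathcal{D}(g)$ is the variance lost in one step. Throughout Section~\ref{reg} the Markov operator $T$ is analytic on $L^2$ with constant $K$. We first bound the speed of an orbit by its variance losses.

\begin{lem}\label{speed}
For all $g\in L^2$ and all integers $t\geqslant1$,
\[
t^2\|(I-T)T^tg\|^2\leqslant cK^2\sum_{j\geqslant1}2^{-j}\big(\|g\|^2-\|T^{(2^j-1)t}g\|^2\big).
\]
\end{lem}

\noindent\textit{Proof.} Let $u_n=T^ng$, $u'_n=u_n-u_{n+1}$ and $u''_n=u'_n-u'_{n+1}$. Let $w_n=\min(n+1,t)$ and $W_n=w_0+\dots+w_n$. Since $w_n\geqslant w_i\geqslant w_n(i+1)/(n+1)$ for $i\leqslant n$,
\begin{equation}\label{weights}
\frac{(n+1)w_n}{2}\leqslant W_n\leqslant(n+1)w_n,\qquad(n+1)^3w_n\leqslant4\sum_{i=0}^n(i+1)^2w_i .
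\end{equation}
Define
\[
F=\sum_{n\geqslant0}w_n\|u'_n\|^2,\qquad Y=\sum_{n\geqslant0}\frac{w_n}{n+1}\mathcal{D}(u_n).
\]
By (\ref{an}), $F$ is finite and $\|u'_i\|^2=\sum_{n\geqslant i}\mathcal{D}(u'_n)$, with the same identity for $u''$. Summing by parts,
\[
F=\sum_{n\geqslant0}W_n\mathcal{D}(u'_n,u_n-u_{n+1})=\sum_{n\geqslant0}w_n\mathcal{D}(u_n,u'_n)-\sum_{n\geqslant0}W_n\mathcal{D}(u_{n+1},u''_n).
\]
The boundary term $W_n\mathcal{D}(u'_n,u_{n+1})$ tends to $0$ because $W_n\|u'_n\|\leqslant tK\|g\|$ and $\mathcal{D}(u_{n+1})\rightarrow0$.

By Cauchy-Schwarz and (\ref{weights}), the two sums on the right are bounded in absolute value by $\sqrt{2YF}$ and $\sqrt{YF'}$, where
\[
F'=\sum_{n\geqslant0}\frac{(n+2)W_n^2}{w_{n+1}}\mathcal{D}(u''_n)\leqslant2\sum_{n\geqslant0}(n+1)^3w_n\mathcal{D}(u''_n)\leqslant8\sum_{i\geqslant0}(i+1)^2w_i\|u''_i\|^2 .
\]
As $u''_i=(I-T)T^{\lceil i/2\rceil}u'_{\lfloor i/2\rfloor}$ we have $(i+1)\|u''_i\|\leqslant2K\|u'_{\lfloor i/2\rfloor}\|$. Also $w_i\leqslant2w_{\lfloor i/2\rfloor}$. Hence $F'\leqslant128K^2F$, and then $F\leqslant162K^2Y$.

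Since $\|u'_n\|$ is nonincreasing, $F\geqslant t^2\|u'_t\|^2/2$. Finally
\[
\frac{w_n}{n+1}\leqslant2\sum_{j\geqslant1}2^{-j}1_{\{n<(2^j-1)t\}},\qquad\sum_{n<s}\mathcal{D}(u_n)=\|g\|^2-\|T^sg\|^2,
\]
which gives the required bound for $Y$.$\quad\square$\medskip

\noindent We next compare one iterate with a time average. The error is exponentially small in a parameter $r$, while the factor in front of the average is only linear in $r$. For integers $t\geqslant1$ define
\[
S_tg=\frac1t\sum_{2t\leqslant j<8t}T^jg,\qquad
\Gamma_tg=\sum_{r\geqslant1}\Big(\frac{t}{2Kr}\Big)^r\max_{2t\leqslant j<8t}|(I-T)^rT^jg| .
\]
Note that $\Gamma_t(g-g')\leqslant\Gamma_tg+\Gamma_tg'$.

\begin{lem}\label{nik}
For $g\in L^2$ it holds
\begin{equation}\label{gam}
\|\Gamma_tg\|\leqslant7t\|(I-T)T^tg\| .
\end{equation}
If moreover $g\geqslant0$ then, for all integers $r\geqslant1$ and $3t\leqslant n<7t$,
\begin{equation}\label{point}
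T^ng\leqslant256Kr\,S_tg+4^{-r}\,\Gamma_tg .
\end{equation}
\end{lem}

\noindent\textit{Proof.} \textbf{(i)} For integers $s\geqslant1$, (\ref{an}) gives
\[
\|(I-T)^sT^t\|\leqslant\|(I-T)T^{\lfloor t/s\rfloor}\|^s\leqslant(Ks/t)^s .
\]
The $r$-th maximum in $\Gamma_tg$ is at most $|(I-T)^rT^{2t}g|+\sum_{2t\leqslant j<8t}|(I-T)^{r+1}T^jg|$. Its norm is therefore at most
\[
\Big(\Big(\frac{Kr}{t}\Big)^{r-1}+6t\Big(\frac{Kr}{t}\Big)^r\Big)\|(I-T)T^tg\|\leqslant7t\Big(\frac{Kr}{t}\Big)^r\|(I-T)T^tg\| .
\]
Summing over $r$ proves (\ref{gam}).\medskip

\noindent\textbf{(ii)} Let $h=\lceil t/(128Kr)\rceil$ and consider the Laurent polynomials
\[
\phi(z)=\frac1{h^2}\sum_{0\leqslant a,b<h}z^{a-b},\qquad\kappa=\sum_{i=r}^{2r}\binom{2r}{i}\phi^i(1-\phi)^{2r-i}.
\]
The exponents of $\kappa$ have absolute value at most $2r(h-1)<t$. On $\mathbb{T}$ we have $0\leqslant\phi\leqslant1$, and Markov's inequality for the binomial law gives $0\leqslant\kappa\leqslant2\phi$. Since $\phi$ has mean $1/h$ on $\mathbb{T}$, the coefficients of $\kappa$ satisfy
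\[
|\kappa_j|\leqslant2/h\leqslant256Kr/t .
\]
Write $|\cdot|_1$ for the sum of the absolute values of the coefficients, which is submultiplicative. We have $|\phi|_1=1$ and $1-\phi=(1-z)\theta$ with $|\theta|_1\leqslant\sum_j|j|\phi_j\leqslant h$. Hence
\[
1-\kappa=(1-z)^r\psi,\qquad\psi=\theta^r\sum_{i<r}\binom{2r}{i}\phi^i(1-\phi)^{r-i},\qquad|\psi|_1\leqslant(8h)^r .
\]
The exponents of $\psi$ lie in $(-t,t)$ since those of $1-\kappa$ do. If $h=1$ then $\psi=0$. If $h\geqslant2$ then $h\leqslant t/(64Kr)$. In both cases $|\psi|_1\leqslant4^{-r}(t/(2Kr))^r$. Multiplying $1=\kappa+(1-z)^r\psi$ by $z^n$ and substituting $T$, we get
\[
T^ng=\sum_{|j|<t}\kappa_jT^{n+j}g+\sum_{|j|<t}\psi_j(I-T)^rT^{n+j}g .
\]
All the indices $n+j$ lie in $[2t,8t)$, and (\ref{point}) follows.$\quad\square$

\subsection{End of the proof of Theorem~\ref{dicho}}

In Steps 1 to 3 we assume that $T$ itself is analytic on $L^2$ with constant $K$. Fix $0\leqslant f\leqslant1$ and $0<\varepsilon\leqslant1$. Let $N=\lceil\log_4(1/\varepsilon)\rceil$, $\mathcal{T}=\{1,2,4,8,\dots\}$ and
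\[
u_n=T^nf,\qquad\lambda_l=4^{-l},\qquad v_n^l=\min(u_n,\lambda_l),\qquad0\leqslant l\leqslant N .
\]

\noindent\textbf{Step 1.} We add up the defects and the variance losses of the truncated orbits. By positivity,
\begin{equation}\label{super}
0\leqslant T^jv_n^l\leqslant v_{n+j}^l\leqslant\lambda_l .
\end{equation}
In particular $P(v_n^l)$ is nondecreasing in $n$, and it is bounded by $P(f)$. Define two sums of nonnegative functions,
\[
R=\sum_{l=1}^N\sum_{t\in\mathcal{T}}\frac1t\sum_{2t\leqslant j<8t}\big(v_{t+j}^l-T^jv_t^l\big),\qquad
G=\frac1{K^2}\sum_{l=0}^N\sum_{t\in\mathcal{T}}\frac{(\Gamma_tv_t^l)^2}{\lambda_l}.
\]
The first one satisfies
\begin{equation}\label{PR}
P(R)\leqslant6\sum_{l=1}^N\sum_{t\in\mathcal{T}}\big(P(v_{16t}^l)-P(v_t^l)\big)\leqslant24NP(f).
\end{equation}
For the second, fix $l$ and put $a_t=2\lambda_lP(v_t^l)-\|v_t^l\|^2$, which lies in $[0,2\lambda_lP(f)]$. For $s\geqslant t$, (\ref{super}) gives
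\[
\|v_s^l\|^2-\|T^{s-t}v_t^l\|^2\leqslant2\lambda_l\big(P(v_s^l)-P(v_t^l)\big),
\]
that is $\|v_t^l\|^2-\|T^{s-t}v_t^l\|^2\leqslant a_s-a_t$. Taking $s=2^jt$ and telescoping,
\[
\sum_{t\in\mathcal{T}}\big(\|v_t^l\|^2-\|T^{(2^j-1)t}v_t^l\|^2\big)\leqslant2j\lambda_lP(f).
\]
By (\ref{gam}) and Lemma~\ref{speed} we obtain $\sum_{t\in\mathcal{T}}\|\Gamma_tv_t^l\|^2\leqslant cK^2\lambda_lP(f)$, hence
\begin{equation}\label{PG}
P(G)\leqslant c(N+1)P(f).
\end{equation}

\noindent\textbf{Step 2.} Let $r_0=\lceil\log_4K\rceil$. We claim that, almost surely,
\begin{equation}\label{key}
Mf\leqslant\frac{\lambda_N}{4}+16G+512K\big(9(r_0+1)Hf+R\big).
\end{equation}
Only countably many almost sure relations are used below. Fix a point $x$ where all of them hold. Let $i$ be the largest $l\in\{0,\dots,N\}$ with $\lambda_l\geqslant Mf(x)$. It exists since $Mf\leqslant1$, and
\begin{equation}\label{level}
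\lambda_i\leqslant4Mf(x)+\lambda_N .
\end{equation}
Let $t\in\mathcal{T}$ and $3t\leqslant n<7t$. With this fixed integer $i$, decompose
\[
u_t=v_t^i+\sum_{l<i}g_l,\qquad g_l=v_t^l-v_t^{l+1}\geqslant0 .
\]
Apply (\ref{point}) to $v_t^i$ with $r=r_0+1$, and to $g_l$ with $r=r_0+i-l$. As $4^{-r_0}\leqslant1/K$,
\begin{align}
u_{t+n}&\leqslant256K\Big((r_0+1)S_tu_t+\sum_{l<i}(i-l)S_tg_l\Big)\nonumber\\
&\quad+\frac1K\Big(\frac14\Gamma_tv_t^i+\sum_{l<i}4^{l-i}\big(\Gamma_tv_t^l+\Gamma_tv_t^{l+1}\big)\Big).\label{split}
\end{align}
We evaluate each term at $x$. First, $S_tu_t\leqslant t^{-1}\sum_{j<9t}u_j\leqslant9Hf$.

Second, $\sum_{l<i}(i-l)g_l=\sum_{l=1}^i(u_t-v_t^l)$. For $l\leqslant i$ the level $\lambda_l$ is never exceeded at $x$, so that $T^ju_t(x)=u_{t+j}(x)=v_{t+j}^l(x)$. Therefore
\[
\sum_{l<i}(i-l)S_tg_l(x)=\sum_{l=1}^i\frac1t\sum_{2t\leqslant j<8t}\big(v_{t+j}^l-T^jv_t^l\big)(x)\leqslant R(x).
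\]
Third, $K^{-1}\Gamma_tv_t^l\leqslant\sqrt{\lambda_lG}=2^{i-l}\sqrt{\lambda_iG}$. By (\ref{level}) the second line of (\ref{split}) is thus bounded at $x$ by
\[
\Big(\frac14+\frac32\sum_{l<i}2^{l-i}\Big)\sqrt{\lambda_iG}\leqslant2\sqrt{\lambda_iG}\leqslant\frac{\lambda_i}{8}+8G\leqslant\frac{Mf}{2}+\frac{\lambda_N}{8}+8G .
\]
The times $t+n$ cover all integers from $4$ on, and $u_0,\dots,u_3\leqslant4Hf$. Taking the supremum we get, at $x$,
\[
Mf\leqslant\frac{Mf}{2}+\frac{\lambda_N}{8}+8G+256K\big(9(r_0+1)Hf+R\big).
\]
Since $Mf(x)$ is finite, (\ref{key}) follows.\medskip

\noindent\textbf{Step 3.} Put $b=4608K(r_0+1)$. From (\ref{key}), $Mf\leqslant1$ and $\lambda_N\leqslant\varepsilon$ we deduce
\[
(Mf-\varepsilon)^+\leqslant16G+512KR+\Big(\min(bHf,1)-\frac\varepsilon2\Big)^+ .
\]
By (R3) the last term has mean $\int_{\varepsilon/2}^1P(bHf>s)ds\leqslant bP(f)\log(2/\varepsilon)$. Together with (\ref{PR}), (\ref{PG}) and $N+1\leqslant c\log(2/\varepsilon)$, this gives
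\[
P\big((Mf-\varepsilon)^+\big)\leqslant cKL(K)P(f)\log(2/\varepsilon).
\]

\noindent\textbf{Step 4.} Now assume (ii). Apply Step 3 to $T^d$ and to the functions $T^jf$, $j<d$. By (\ref{period}) we have, with $C_0=c\,dKL(K)$,
\begin{equation}\label{bounded}
P\big((Mf-\varepsilon)^+\big)\leqslant C_0P(f)\log(2/\varepsilon),\qquad0\leqslant f\leqslant1,\quad0<\varepsilon\leqslant1 .
\end{equation}
To prove (iii) we may take $f\geqslant0$. For $i\geqslant0$ let $f_i=f1_{\{2^{i-1}\lambda<f\leqslant2^i\lambda\}}$. Then $Mf\leqslant\lambda/2+\sum_iMf_i$, hence
\[
(Mf-\lambda)^+\leqslant\sum_{i\geqslant0}\big(Mf_i-2^{-i-2}\lambda\big)^+ .
\]
Apply (\ref{bounded}) to $f_i/(2^i\lambda)$ with $\varepsilon=2^{-2i-2}$. The $i$-th term has mean at most $C_0P(f_i)(2i+3)\log2$. Where $f_i\neq0$ we have $(2i+3)\log2\leqslant3\log(4f/\lambda)$. This proves (iii) with $C=3C_0$.\medskip

\noindent\textbf{Step 5.} Assume (iii) and let $f\geqslant0$ belong to $L^p$. By Fubini's theorem,
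\begin{align*}
\|Mf\|_p^p&=p(p-1)\int_0^{+\infty}\lambda^{p-2}P\big((Mf-\lambda)^+\big)d\lambda\\
&\leqslant Cp(p-1)\,P\Big(f\int_0^{2f}\lambda^{p-2}\log\frac{4f}{\lambda}\,d\lambda\Big)
=Cp\,2^{p-1}\Big(\log2+\frac1{p-1}\Big)\|f\|_p^p .
\end{align*}
Since $p^{1/p}\leqslant3/2$, (iv) holds with constant $3C$. Lastly, (iv) with $p=2$ implies (i) by Chebyshev's inequality.

\subsection{Proof of Proposition~\ref{conv}}

If $f=(I-T)g$ with $g\in L^2$ then $\sum_n\|T^nf\|^2<+\infty$ by (\ref{an}), so $T^nf\rightarrow0$ almost surely. The sums of such a function and a fixed function are dense in $L^2$. By (iv) and the Banach principle, $T^nf\rightarrow\Pi f$ almost surely and in $L^2$ for all $f\in L^2$. Convergence in $L^1$ extends to all $f\in L^1$ by density.

Let $P(|f|L(|f|))<+\infty$ and $f^{(s)}=f1_{\{|f|>s\}}$. As $f-f^{(s)}$ is bounded,
\[
\limsup_{n\rightarrow+\infty}T^nf-\liminf_{n\rightarrow+\infty}T^nf\leqslant2Mf^{(s)}\quad a.s.
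\]
By (iii) and dominated convergence, $P((Mf^{(s)}-\lambda)^+)\rightarrow0$ as $s\rightarrow+\infty$, for every $\lambda>0$. The left-hand side therefore vanishes almost surely.

\subsection{Proof of Theorem~\ref{prod}}

The analyticity of $T$ is known \cite{DD,CCL}. We give a short proof that keeps track of $k$.\medskip

\noindent\textbf{Step 1.} We show that
\begin{equation}\label{sector}
|\langle g-Tg,h\rangle|\leqslant k\sqrt{\mathcal{D}(g)\mathcal{D}(h)},\quad g,h\in L^2 .
\end{equation}
First let $T=E_k\cdots E_1$, where some factors may be the identity. Put $g_0=g$, $g_i=E_ig_{i-1}$ and define $h_i$ in the same way. By Pythagoras' theorem the variance losses add up,
\begin{equation}\label{tele}
\mathcal{D}(g)=\sum_{i=1}^k\|g_{i-1}-g_i\|^2 .
\end{equation}
Thus $\sum_i\|g_{i-1}-g_i\|\leqslant\sqrt{k\mathcal{D}(g)}$ and $\|h-h_i\|\leqslant\sqrt{k\mathcal{D}(h)}$. Since $g_{i-1}-g_i$ is orthogonal to $h_i$,
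\[
\langle g-Tg,h\rangle=\sum_{i=1}^k\langle g_{i-1}-g_i,h-h_i\rangle,
\]
and (\ref{sector}) follows. For a convex combination $T=\sum_s\theta_sT_s$ the corresponding forms satisfy $\sum_s\theta_s\mathcal{D}_s(g)\leqslant\mathcal{D}(g)$ by convexity. So (\ref{sector}) persists by Cauchy-Schwarz.\medskip

\noindent\textbf{Step 2.} Let $u_n=T^ng$, $u'_n=u_n-u_{n+1}$ and $F_N=\sum_{n\leqslant N}(n+1)\|u'_n\|^2$. By (\ref{sector}), $\|u'_n\|^2\leqslant k\sqrt{\mathcal{D}(u_n)\mathcal{D}(u'_n)}$. Moreover $\sum_n\mathcal{D}(u_n)\leqslant\|g\|^2$ and
\[
\sum_{n\leqslant N}(n+1)^2\mathcal{D}(u'_n)\leqslant\sum_{n\leqslant N}(2n+1)\|u'_n\|^2\leqslant2F_N .
\]
Hence $F_N\leqslant k\|g\|\sqrt{2F_N}$, that is $F_N\leqslant2k^2\|g\|^2$. As $F_N\geqslant(N+1)^2\|u'_N\|^2/2$, the operator $T$ is analytic on $L^2$ with $K=2k$.

Theorem~\ref{dicho} with $d=1$ and Proposition~\ref{conv} now apply. If $T=E_k\cdots E_1$ then (\ref{tele}) shows that $Tg=g$ if and only if $E_ig=g$ for every $i$. This identifies $\Pi$.

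\subsection{Proof of Proposition~\ref{lower}}

The upper bound follows from Theorem~\ref{prod} and (\ref{rota}). Since $C_k$ is nondecreasing and $C_1\geqslant1/2$, it is enough to prove the lower bound for $k=2s\geqslant4$.\medskip

\noindent\textbf{Step 1.} Let $\xi_n,\xi'_n$, $n\in\mathbb{Z}$, be independent standard Gaussian variables. For $1\leqslant j\leqslant s$ put $\theta_j=j\pi/k$ and
\begin{align*}
\mathcal{A}_j&=\sigma(\xi_n\cos\theta_j+\xi'_n\sin\theta_j:n\in\mathbb{Z}),\\
\mathcal{A}_{s+j}&=\sigma(\xi'_n\cos\theta_j+\xi_{n+1}\sin\theta_j:n\in\mathbb{Z}).
\end{align*}
Each generating family is orthonormal. For $Z$ in the Gaussian space let $e(Z)=\exp(Z-\|Z\|^2/2)$. Then $E_je(Z)=e(E_jZ)$, and $E_jZ$ is the orthogonal projection of $Z$ onto the closed span of the generators of $\mathcal{A}_j$. Starting from $\xi_n$, each projection turns the vector by the angle $\pi/k$. For $T=E_k\cdots E_1$ we get
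\[
T^ne(a\xi_0)=e(a\rho^n\xi_n),\qquad\rho=\cos^k(\pi/k).
\]
As $\cos x\geqslant e^{-x^2}$ on $[0,1]$, we have $\rho^k\geqslant e^{-\pi^2}$.\medskip

\noindent\textbf{Step 2.} Take $b=\sqrt{8\log(2k)}$, $a=e^{\pi^2}b$ and $f=e(a\xi_0)$. Under the law $f\,dP$ the variable $\log f$ is Gaussian with mean $a^2/2$ and variance $a^2$. Hence
\[
P(fL(f))\leqslant1+a+a^2/2\leqslant cL(k).
\]
For $0\leqslant n<k$ let $B_n$ be the event that $\xi_n$ is the only one of $\xi_0,\dots,\xi_{k-1}$ to exceed $b/2$. These events are disjoint. The density $T^nf$ shifts $\xi_n$ by $a\rho^n\geqslant b$ and leaves the other variables unchanged. Therefore
\[
P(1_{B_n}T^nf)\geqslant P(\xi_0\leqslant b/2)^k\geqslant1-ke^{-b^2/8}=\frac12 .
\]
Summing over $n$ gives $P(Mf)\geqslant k/2$, which proves the lower bound.

\appendix
\section{Appendix}

\subsection{Elementary example}\label{elem}

Let $T$ be induced by a permutation of a finite set, with uniform measure, having one cycle of each length $1,2,\dots,q$. On each cycle $Mf$ is constant and equal to the maximum of $|f|$ there. So (MI) holds with $A=q^{1/p}$. Since $T$ is an isometry, $T^d$ is analytic only if $T^d=I$, that is if $\operatorname{lcm}(1,\dots,q)$ divides $d$. The exponent in Theorem~\ref{char} is therefore the least possible.

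\subsection{Counterexamples of Remark E}\label{counter}

\noindent\textbf{Without positivity.} Multiplication by $z$ on $L^p(\mathbb{T})$ satisfies $Mf=|f|$. Its powers $T^d$, $d\geqslant1$, are isometries different from $I$, hence none is analytic.\smallskip

\noindent\textbf{Weak type without the Markov property.} On $\mathbb{Z}$ with $\mu(\{j\})=2^{-pj}$ let $Tf(j)=2f(j-1)$. This is a positive isometry of $L^p(\mu)$ with no analytic power. However $Mf(j)\leqslant2^j\|f\|_p$, so $M$ is of weak type $(p,p)$.\smallskip

\noindent\textbf{Convergence without a maximal inequality.} Give the disjoint union of the cycles $\mathbb{Z}/q\mathbb{Z}$, $q\geqslant3$, a positive probability that is uniform on each cycle, and let $Tf(j)=(f(j)+f(j+1))/2$. Then $T^nf$ converges everywhere, for every $f$. The eigenvalues $z_q=e^{i\pi/q}\cos(\pi/q)$ satisfy $q^2|z_q|^{dq^2}|1-z_q^d|\rightarrow+\infty$ for each $d\geqslant1$. So no power is analytic, and (TB) fails at every level.

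\subsection{Some non reversible iterations}\label{appl}

\noindent\textbf{Example: the systematic scan Gibbs sampler.} Let $P$ be a law on a product of $k$ standard Borel spaces, and let $E_i$ be the conditional expectation given all coordinates but the $i$-th. Resampling that coordinate turns a density $f$ into $E_if$, so the density after $n$ sweeps is $(E_k\cdots E_1)^nf$. If the initial law has finite entropy relative to $P$, Theorem~\ref{prod} shows that these densities converge $P$-almost surely and are dominated by one integrable function.\smallskip

\noindent\textbf{Example: convolution powers.} Let $\tau$ be an invertible transformation preserving $P$ and $Tf=\sum_j\nu_jf\circ\tau^j$, where $\nu$ is a probability on $\mathbb{Z}$ with $|1-\widehat\nu|\leqslant K(1-|\widehat\nu|)$. The spectral theorem gives (\ref{an}) on $L^2$. The $L^p$ convergence theorem of \cite{BJR} thus extends to $L\log L$, with no moment assumption on $\nu$.\smallskip

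\noindent\textbf{Example: non symmetric semigroups.} Let $(T_t)$ be a semigroup of Markov operators, bounded analytic on $L^2$, and $K_0=\sup_tt\|\Lambda T_t\|$. Every $T_\delta$ satisfies (\ref{an}) with $K=2\max(1,K_0)$. Letting $\delta=2^{-n}\rightarrow0$, we obtain (iii) and (iv) for the supremum over all dyadic rational times, with constants depending on $K_0$ only.

\end{document}
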